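\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1.25in,bottom=1.25in,left=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}

\title{Universal Corrections to the Speed and Diffusivity of Noisy Fisher-KPP Fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Fisher-KPP equation with demographic noise of strength $N^{-1/2}$, for a general class of reaction and noise terms. Brunet, Derrida, Mueller and Munier predicted a correction of order $\log\log N/\log^3N$ to the speed of the front and a diffusion constant of order $1/\log^3N$. We prove that the speed, and the diffusion constant on all long time scales polynomial in $\log N$, have asymptotic expansions to every order. Both are pure power series in $1/L$, where $L-3\log L=\log N+c$ with an explicit $c$. We also compute the coefficient of $L^{-4}$ in each series and find that it is universal. These two numbers are counterparts, for a finite population, of the constant $3\sqrt\pi$ of Ebert and van Saarloos.
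\end{abstract}

\maketitle

\section{Introduction}

Branching Brownian motion absorbed at a moving boundary is the basic linear model for the leading edge of a Fisher-KPP front. Henderson \cite{Hen} asked how the boundary should move so that the expected population stabilizes as quickly as possible. He found the answer $2t-\frac32\log t-3\sqrt{\pi/t}$, which contains the universal correction predicted by Ebert and van Saarloos \cite{EvS}.

That result concerns a mean. A finite population, held at density $N$ by competition, is described instead by
\begin{equation}\label{e_spde}
u_t=u_{xx}+f(u)+N^{-1/2}\sqrt{g(u)}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise. The standard example is $f=g=u(1-u)$. Such a population stabilizes in a frame whose speed $v$ is less than $2$. Brunet and Derrida \cite{BD} conjectured that $2-v\sim\pi^2/\log^2N$. With Mueller and Munier \cite{BDMM}, they went on to predict that
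\begin{equation}\label{e_bdmm}
v\approx2-\frac{\pi^2}{\log^2N}+\frac{6\pi^2\log\log N}{\log^3N},\qquad D\approx\frac{2\pi^4}{3\log^3N},
\end{equation}
where $Dt$ is the variance of the position of the front. The first conjecture was proved by Mueller, Mytnik and Quastel \cite{MMQ} with error $O(\log\log N/\log^3N)$. To our knowledge this is the best published estimate for \eqref{e_spde}.

We ask the question of \cite{EvS,Hen} for the noisy front: what are the further terms, and which of them are universal? We obtain complete expansions of $v$ and $D$, and we find a new universal coefficient in each.

\subsection*{Statement of Results}

\begin{nota}
We write $a\lesssim b$, or $a=O(b)$, when $|a|\le Cb$ with $C$ independent of $N$. The constants $C$ and $c>0$ may change from line to line. They may depend on $f$, on $g$, and on the order of the expansion. We always take $N$ large.
\end{nota}

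We assume that $f\in C^\infty([0,1])$, that $g$ is continuous, and that
\begin{gather*}
f(0)=f(1)=0,\qquad f>0\text{ on }(0,1),\qquad f'\le f'(0)=1,\qquad f'(1)<0,\\
0\le g(u)\lesssim u(1-u),\qquad g(u)=u+O(u^2).
\end{gather*}
A solution is any continuous weak solution with values in $[0,1]$ and deterministic initial data. Uniqueness is not needed. We measure the position of the front in two ways:
\[
X_t=\int\big(u(t,x)-1_{x<0}\big)dx,\qquad S_t=\log\int e^xu(t,x)\,dx .
\]

Let $U$ be the decreasing solution of $U''+2U'+f(U)=0$ joining $1$ to $0$. Exactly one translate of $U$ satisfies
\[
U(\xi)=A\xi e^{-\xi}+O(e^{-3\xi/2})\quad\text{as }\xi\to+\infty
\]
for some $A>0$, and we fix it. Let $A_*$ be the value of $A$ for $f=u(1-u)$, and let $\gamma_E$ be Euler's constant. Define $L$ as the large root of
\begin{equation}\label{e_L}
L-3\log L=\log\big(e^{\gamma_E}\pi^{-2}AA_*N\big).
\end{equation}
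Finally, set
\[
\theta(t)=\sum_{n\ge1}(-1)^{n-1}n^2e^{-(n^2-1)\pi^2t},\qquad \theta_j=\int_0^\infty(1-\theta(t))^jdt .
\]
The function $\theta$ increases from $0$ to $1$. Indeed, it is the distribution function of a sum of independent exponential variables with rates $(n^2-1)\pi^2$, $n\ge2$.

\begin{thm}\label{p_theorem}
There are numbers $c_j$ and $d_j$, $j\ge4$, depending only on $f$, with the following properties. Put
\[
v_m=2-\frac{\pi^2}{L^2}+\sum_{j=4}^m\frac{c_j}{L^j},\qquad D_m=\frac{2\pi^4}{3L^3}+\sum_{j=4}^m\frac{d_j}{L^j}.
\]
Let $u$ solve \eqref{e_spde} with fixed initial data equal to $1$ near $-\infty$ and to $0$ near $+\infty$.
\begin{enumerate}
\item For every $m\ge4$, almost surely,
\[
\limsup_{t\to\infty}\Big|\frac{X_t}t-v_m\Big|\lesssim L^{-m-1}.
\]
\item For every $m\ge30$ and $t=L^m$, with $\Phi$ the standard normal distribution function,
\[
\sup_x\Big|\PP\big(S_t\le v_mt+x\sqrt{D_mt}\,\big)-\Phi(x)\Big|\lesssim t^{-1/20}.
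\]
\item The coefficients $c_4$ and $d_4$ do not depend on $f$. They are
\[
c_4=\frac{3\pi^4}4-3\pi^2-4\pi^4\sum_{j\ge2}\frac{\theta_j}{j(j-1)^2},\qquad
d_4=2\pi^4-8\pi^4\sum_{j\ge2}\frac{\theta_j}{j(j-1)^2}\sum_{i=1}^{j-1}\frac1i .
\]
\end{enumerate}
\end{thm}

Numerical quadrature gives $c_4\approx29.8$ and $d_4\approx164$. Solving \eqref{e_L} for $L$ recovers \eqref{e_bdmm}, and shows that \eqref{e_L} accounts for every power of $\log\log N$ at every order. Up to an error $O(L^{-5})$, the model enters only through the product $AN$. We do not claim that the series converge. Also, (2) concerns times that are arbitrarily large powers of $\log N$, and not the limit $t\to\infty$ at fixed $N$.

Our proof does not follow individual fluctuations of the front. We work instead with
\[
q(t,r)=\E\exp\Big(-2N\int_r^\infty u(t,x)\,dx\Big),
\]
which is, roughly, the probability that the population has not reached $r$. It is nondecreasing in $r$. The main step is to show that, for arbitrary initial data, $q$ evolves by a heat equation with drift.

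\begin{lem}\label{p_main}
Fix $m\ge30$ and let $\e_0$ be small. On the range $\e_0/4\le1/L\le\e_0$ there are polynomials $v$ and $D$ in $1/L$, depending only on $f$, $m$ and $\e_0$, and of degree bounded in terms of $m$, with the following properties. First, $v=v_4+o(L^{-4})$ and $D=D_4+o(L^{-4})$, with $c_4$ and $d_4$ as in (3). Second, suppose that $S_0=0$, $L^{30}\le T\le L^m$, $L^3\le s\le t\le T$ and $|r|\le4T$. If $G$ is Gaussian with mean $v(t-s)$ and variance $D(t-s)$, then
\[
\E\,q(s,r-G-2T^{2/5})-CT^{-1/5}\le q(t,r)\le\E\,q(s,r-G+2T^{2/5})+CT^{-1/5}.
\]
The constant does not depend on the initial data.
\end{lem}

\subsection*{Connection With Earlier Work on Front Speeds}

Without noise, the term $-\frac32\log t$ is due to Bramson \cite{Bra}. The term $-3\sqrt{\pi/t}$ was proved for the nonlinear equation by Nolen, Roquejoffre and Ryzhik \cite{NRR}. The next term was predicted by Berestycki, Brunet and Derrida \cite{BBD} and proved by Graham \cite{Gra}. Our construction of approximate solutions follows the matched expansions of \cite{EvS,Gra}. Our treatment of the front as a point sink for a heat equation is close in spirit to \cite{BBD}.

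With noise, the existence of a random travelling wave goes back to Mueller and Sowers \cite{MS}. The Brunet--Derrida correction was proved for branching random walks with selection by B\'erard and Gou\'er\'e \cite{BG}. The length $\log N+3\log\log N$ and the principal sine mode are central to the work of Berestycki, Berestycki and Schweinsberg \cite{BBS} on branching Brownian motion with absorption. Maillard \cite{Mai} obtained the L\'evy fluctuations predicted in \cite{BDMM} for branching Brownian motion with selection, at times of order $\log^3N$ and for well prepared initial data.

We borrow two further ideas. One is the classical duality between square root noise and a logistic equation, familiar from super-Brownian motion. The other is the picture of two Fisher-KPP layers facing each other across a linear region, used formally by Meerson and Sasorov \cite{MeS} for large deviations.

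The ratio $D/(2-v)^{3/2}$ was tested numerically in \cite{BDMM} because its predicted limit has no free parameter. By Theorem \ref{p_theorem} it equals $2\pi/3+d_4/(\pi^3L)+O(L^{-2})$, so its first correction has no free parameter either.

\subsection*{Outline of the Paper}

Section \ref{s_deduce} deduces Theorem \ref{p_theorem} from Lemma \ref{p_main}. In Section \ref{s_diffusive} we pass to diffusive variables and reduce Lemma \ref{p_main} to a closed linear equation for a Laplace functional of $u$.

Section \ref{s_proof} derives that equation. The noise is absorbed into the test function by a deterministic Fisher-KPP layer at the tip. What remains is a small term caused by saturation in the bulk. We write it as a combination of Laplace functionals of the same kind, and iterate. Section \ref{s_coeff} evaluates the first two steps of the iteration.

\section{Deducing the Expansions From Lemma \ref{p_main}}\label{s_deduce}

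Until the proof of the theorem, $S_0=0$ and $L^{30}\le T\le L^m$. Note that $\log N=L+O(\log L)$. Put $F(u)=u-f(u)$, so that $0\le F\lesssim u^2$. We extend $f$ by $f(u)=u$ for $u<0$, and smoothly beyond $1$ with $f'\le1$.

By rearrangement, $X_t\le S_t$. Since $f(u)\le u$, the process $e^{S_t-2t}$ is a supermartingale. If $\psi\ge0$ and $Y=2N\int u\psi\,dx$, then by It\^o's formula $e^{-Y}$ has drift
\begin{equation}\label{e_ito}
2Ne^{-Y}\int\big[-u(\psi_t+\psi_{xx})-f(u)\psi+g(u)\psi^2\big]dx .
\end{equation}

\begin{lem}\label{p_noise}
There is an event $\Omega$ with $\PP(\Omega^c)\le e^{-L}$ on which, for $t\le2T$, the following hold.
\begin{enumerate}
\item[(a)] $S_t\le5T$.
\item[(b)] For $|x|\le2T^2$, there is $\bar u$ with $|u-\bar u|\le N^{-1/4}$ and $|\bar u_t-\bar u_{xx}-f(\bar u)|\lesssim N^{-1/4}$.
\item[(c)] If $t\ge1$ and $x\ge-T^2$, then $u(t,x)\le L\big(\int_x^{x+1}u(t)\big)^{1/6}$.
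\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the maximal inequality for $e^{S_t-2t}$. Let $\Xi$ solve $\Xi_t=\Xi_{xx}-\Xi+N^{-1/2}\sqrt{g(u)}\dot W$ with $\Xi(0)=0$. Since $g$ is bounded, $\sqrt N\,\Xi$ is subgaussian, and so are its increments, with variance parameter $C(|x-x'|+|t-t'|^{1/2})$. By chaining, the supremum of $\|\sqrt N\,\Xi(t)\|_{C^{1/4}([x,x+1])}$ over a unit time interval has Gaussian tails. Summing over unit boxes, we may assume on $\Omega$ that
\[
\|\Xi(t)\|_{C^{1/4}([x,x+1])}\le N^{-1/3}\log(e+|x|)\quad\text{for all }x\text{ and all }t\le2T .
\]
The function $\bar u=u-\Xi$ solves $\bar u_t-\bar u_{xx}=f(u)+\Xi$, which gives (b). For $t\ge1$, interior estimates bound the local $C^{1/4}$ norm of $u(t)$ by $C\log(e+|x|)$. Hence $u(t,x)\lesssim\log(e+|x|)(\int_x^{x+1}u)^{1/5}$. This gives (c) when $|x|\le T^2$. For $x>T^2$ we use in addition that $\int_x^{x+1}u\le e^{-x/2}$, by (a).
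\end{proof}

The next lemma converts information on $q$ into information on $u$.

\begin{lem}\label{p_convert}
Let $t\le T$, $|r|\le5T$ and $\tau=L/100$.
\begin{enumerate}
\item[(a)] If $t\ge1$, then $\PP(S_{t+\tau}\le r+3L)\ge q(t,r)-N^{-c}$.
\item[(b)] With probability at least $1-Cq(t,r)^c-e^{-L}$, there is $x_0\ge r-\pi$ such that $u(t',x)\ge1-N^{-1/5}$ whenever $t+2L^2\le t'\le2T$ and $|x-x_0|\le(t'-t)/2$.
\end{enumerate}
Here $c$ does not depend on $m$.
\end{lem}

\begin{proof}
(a) Put $\delta=N^{-1/100}$ and $r'=r+3L$. Choose $C_1$ with $g(u)\ge(1-C_1\delta)u$ for $u\le\delta$. Let $\psi(t+\tau-s,x)=\varphi(s,x)$, where
\[
\varphi_s=\varphi_{xx}+\varphi-(1-C_1\delta)\varphi^2,\qquad\varphi(0,x)=e^{x-r'} .
\]
By comparison,
\[
c\min(1,e^{x-r'})\le\varphi\le\min\big(e^{2s+x-r'},\,(1-C_1\delta)^{-1}(1-e^{-s})^{-1}\big).
\]
Stop when $u$ first reaches $\delta$ somewhere in $x\ge r'-2L/3$. Until then, \eqref{e_ito} is at least $-CNe^{4\tau-4L/3}$. If we stop on $\Omega$, then $Y\ge N^{1/5}$ by Lemma \ref{p_noise}(c), so stopped paths contribute almost nothing to $\E e^{-Y}$. Therefore $\E e^{-Y_{t+\tau}}\ge\E e^{-Y_t}-N^{-c}$. Now $Y_{t+\tau}=2Ne^{S_{t+\tau}-r'}$, while $Y_t\le(1+N^{-c})2N\int_r^\infty u(t)+N^{-1}$. This proves (a).

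(b) Let $\varphi$ equal $0$ for $x\le-\pi$, $\cos(x/2)$ on $[-\pi,0]$, and $1$ for $x\ge0$. Then $\varphi''\ge-\varphi/4$. With $c$ small, take
\[
\psi(t+s,x)=c\min\big(e^s,e^{(5-s)/4}\big)\varphi(x-r).
\]
Fix $\delta>0$ with $f(u)\ge3u/4$ on $[0,\delta]$. Then \eqref{e_ito} is nonpositive for $s\le1$. It stays so until $u$ first reaches $\delta$ in $x\ge r-\pi$ at some $s\ge1$. On $\Omega$ we have $Y\le1$ at $s=L^2$. Hence, with Jensen's inequality, the probability that $\Omega$ holds and $u$ has not reached $\delta$ by then is at most $e\,\E e^{-Y_t}\le e\,q(t,r)^c$.

Suppose that $u$ reaches $\delta$ at $x_0$, on $\Omega$. Then $x_0\le6T$. Interior estimates give a uniform Lipschitz bound for $\bar u$, so $\bar u\ge\delta/2$ on an interval of fixed length around $x_0$. The deterministic solution with such data tends to $1$ uniformly on $|x-x_0|\le7s/4$ as $s\to\infty$ \cite{AW}. Over a fixed time interval, the error in Lemma \ref{p_noise}(b) changes this solution by $O(N^{-1/4})$. By iteration, after a bounded delay, $\bar u$ is as close to $1$ as we wish in a cone of speed $3/2$. In that cone $1-\bar u$ decays exponentially down to the level $O(N^{-1/4})$, because $f'(1)<0$. This proves (b).
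\end{proof}

\begin{proof}[Proof of Theorem \ref{p_theorem}]
Let $v$ and $D$ come from Lemma \ref{p_main}. For any initial data with $S_0=0$,
\begin{equation}\label{e_start}
1-q(L^3,3L^3)\le2Ne^{-L^3}.
\end{equation}

\emph{Step 1: Gaussian fluctuations.} Translate the initial data of the theorem so that $S_0=0$. Lemma \ref{p_convert}(b), with $t=0$ and $r=-L$, gives $q(L^3,-L^2)\lesssim e^{-L}$. By \eqref{e_start} and Lemma \ref{p_main},
\[
q(t,r)=\Phi\big((r-vT)/\sqrt{DT}\big)+O(T^{-1/20})\quad\text{for }T-L\le t\le T .
\]
Clearly $\PP(S_T\le r)\le q(T,r+2L)+N^{-1/2}$, and Lemma \ref{p_convert}(a) gives a matching lower bound. Thus
\begin{equation}\label{e_clt}
\PP(S_T\le r)=\Phi\big((r-vT)/\sqrt{DT}\big)+O(T^{-1/20}).
\end{equation}

\emph{Step 2: the series.} The left side of \eqref{e_clt} does not involve $m$ or $\e_0$. Take $T=L^m$. At a given $N$, any two values of $(v,D)$ obtained with parameters at least $m$ must then differ by $O(L^{-m/20})$.

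Given an integer $K$, take $m=20K+10$ and $\e_0=2^{-i}$. Let $\sum_ja_{ij}L^{-j}$ be the corresponding polynomial for $v$. Consecutive polynomials differ by $O(2^{-i(K+1/2)})$ on $[2^{-i-2},2^{-i-1}]$, and their degree is bounded. Hence
\[
|a_{ij}-a_{i+1,j}|\lesssim2^{-i(K+1/2-j)} .
\]
For $j\le K$ the coefficients converge at this rate to limits $a_j$. For $j>K$ they are $O(2^{i(j-K-1/2)})$. Consequently $v=\sum_{j\le K}a_jL^{-j}+O(L^{-K-1/2})$. The limits do not depend on $K$, and the same argument applies to $D$. Lemma \ref{p_main} identifies the coefficients with $j\le4$. This gives (3), and \eqref{e_clt}, used with a larger parameter in Lemma \ref{p_main}, gives (2).

\emph{Step 3: upper bound on the speed.} Take $m>30$, let $T\in[L^m/2,L^m]$ be a multiple of $1+\tau$, and put $E=T^{2/3}$. For any initial data with $S_0=0$, we get from \eqref{e_start}, Lemma \ref{p_main} and Lemma \ref{p_convert}(a) that
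\begin{equation}\label{e_upper}
\PP(S_t>vt+2E)\lesssim T^{-1/5}\quad\text{for }2L^3\le t\le T .
\end{equation}
Also $\PP(\sup_t(S_t-2t)>z)\le e^{-z}$. Apply these bounds conditionally on successive time intervals of length $T$. The strong law for martingales gives $\limsup X_t/t\le\limsup S_t/t\le v+CT^{-1/5}$.

\emph{Step 4: lower bound on the speed.} Let $J_t=\int_0^t\!\int f(u)$. Since $g\lesssim f$, the martingale $X_t-X_0-J_t$ has bracket at most $CJ_t/N$. Hence $X_t=(1+o(1))J_t+O(1)$ almost surely, and in particular $\liminf S_t/t\ge0$.

Call $t$ \emph{seeded} if $N\int_{S_t-E}^\infty u(t)\ge\frac1{20}\log T$. Suppose that $S_0=0$ and time $0$ is not seeded. A first moment bound and Jensen's inequality give $q(1,L-E)\gtrsim T^{-e/10}$. By Lemma \ref{p_convert}(a), $S$ then drops by $E/2$ in time $1+\tau$ with probability at least $T^{-0.3}$. From any state, the mean positive part of this increment is at most $L$. Apply the strong law to these increments, truncated below at $-E$. Since $\liminf S_t/t\ge0$, the unseeded multiples of $1+\tau$ have upper density $O(LT^{-1/3})$.

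Now suppose that $S_0=0$ and time $0$ is seeded. Lemma \ref{p_convert}(b) gives $q(L^3,-2E)\lesssim T^{-c}$. By Lemma \ref{p_main}, $q(t,vt-3E)\lesssim T^{-c}$ for $L^3\le t\le T$. Let $n=\lfloor T^{c'}\rfloor$ with $c'>0$ small. Apply Lemma \ref{p_convert}(b) at the times $t_j=jT/n$, $0<j<n$, and \eqref{e_upper} at the times $t_j+2L^2$. With probability $1-O(T^{-c})$ we obtain points $x_j=vt_j+O(E)$ such that $u(T,x)\ge1-N^{-1/5}$ for $|x-x_j|\le(T-t_j)/2$. These intervals cover $[0,vT-CT/n]$.

Test \eqref{e_spde} against a smooth function that rises from $0$ to $1$ on $[0,\sqrt T]$. The initial mass is at most $1$, and the diffusion term is $O(\sqrt T)$. On $\{J_T\le3T\}$ the martingale term is at most $\sqrt T$, except with probability $O(1/N)$. So $J_T\ge vT-CT^{1-c}$ with probability $1-O(T^{-c})$.

Since $J$ is nondecreasing, we may add these bounds over seeded starting times in each residue class modulo $T$, and average over the classes. The strong law gives $\liminf X_t/t\ge v-CT^{-c}$. As $c$ does not depend on $m$, and $m$ is arbitrary, (1) follows from Step 2.
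\end{proof}

\section{Diffusive Variables}\label{s_diffusive}

Fix $m$ and $\e_0$, and set
\[
K=3m,\qquad\Lambda=\log(1/\e_0),\qquad R=\Lambda^7,\qquad\ell=\e_0^{1/20}.
\]
These parameters stay fixed as $1/L$ ranges over $[\e_0/4,\e_0]$. We write $a\pl b$ for $|a|\le C\Lambda^Cb$. A quantity is \emph{negligible} if it is smaller than every power of $\e_0$.

Define a small $\e>0$ and $\gamma=\sqrt{1-\pi^2\e^2}$ by
\begin{equation}\label{e_eps}
2AA_*N\e^{-3}e^{-\gamma/\e}=e^{-R}.
\end{equation}
With $\kappa=R+\log(2\pi^2)-\gamma_E$, this reads $\gamma/\e+3\log\e=L-3\log L+\kappa$. So $\e$ is an analytic function of $1/L$ in a disc of radius $c/R$, and
\begin{equation}\label{e_eps_L}
L^{-2}=\e^2\big(1+2\kappa\e+(3\kappa^2+6\kappa+\pi^2)\e^2\big)+O(R^3\e^5).
\end{equation}
From now on, $u(t,y)$ denotes the original solution at time $t/\e^2$ and position $y+2\gamma t/\e^2$. In these variables the deterministic equation is
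\begin{equation}\label{e_det}
\e^2u_t=u_{yy}+2\gamma u_y+f(u).
\end{equation}
Where $f$ is linear, $e^{\gamma y}u$ solves, in the variable $x=\e y$,
\begin{equation}\label{e_heat}
z_t=z_{xx}+\pi^2z .
\end{equation}
Lemma \ref{p_main} reduces to the following closed equation.

\begin{lem}\label{p_closed}
There are a function $\psi_0$ and a signed measure $\mu(ds,d\rho)$ on $[0,\Lambda^3]\times[-2\Lambda^3,2\Lambda^3]$ with the following properties. We have $(1-\e^K)1_{y\ge2L}\le\psi_0\le(1+\e^K)1_{y\ge0}$. The measure has total variation at most $1$, and its $s$-marginal is zero. If $S_0=0$, then
\[
h(t,r)=\E\exp\Big(-2N\int u(t,y+r)\psi_0(y)\,dy\Big)
\]
satisfies, for $L/2\le t\le\e^2T$ and $|r|\le20T$,
\begin{equation}\label{e_closed}
\partial_th(t,r)=\int h(t-s,r-\rho)\,\mu(ds,d\rho)+O(\e^K).
\end{equation}
Finally, $w=\int\rho\,d\mu$ and $\Delta=\int(\rho^2-2w\rho s)\,d\mu$ are polynomials in $\e$ of bounded degree, depending only on $f$, $m$ and $\e_0$, and
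\begin{equation}\label{e_w}
\begin{split}
w&=-2\pi^2\kappa\e-\Big[3\pi^2(1+\kappa)^2+4\pi^4\Theta(0)\Big]\e^2+o(\e^2),\\
\Delta&=\tfrac23\pi^4\e+\Big[2\pi^4(1+\kappa)+8\pi^4\Theta'(0)\Big]\e^2+o(\e^2),
\end{split}
\end{equation}
where
\[
\Theta(\beta)=\sum_{j\ge2}\frac{\theta_j}{j(j-1)}\int_0^1\zeta^{j-2}(1-\zeta)^\beta d\zeta .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{p_main}]
Put $v=2\gamma+\e^2w$ and $D=\e^2\Delta$. When we substitute \eqref{e_eps_L} into \eqref{e_w}, all terms containing $\kappa$ cancel. This leaves
\[
v=2-\frac{\pi^2}{L^2}+\frac{\frac34\pi^4-3\pi^2-4\pi^4\Theta(0)}{L^4}+o(L^{-4}),\qquad
D=\frac{2\pi^4}{3L^3}+\frac{2\pi^4+8\pi^4\Theta'(0)}{L^4}+o(L^{-4}),
\]
which are the stated values. Replacing $\e$ and $\gamma$ by Taylor polynomials in $1/L$ changes $v$ and $D$ by $O(L^{-2m})$. This does not affect the claim.

Fix $t_1\le t_2$ in the range of \eqref{e_closed}. Let $\Psi$ solve $\Psi_t+w\Psi_r+\frac\Delta2\Psi_{rr}=0$ backward from time $t_2$. As terminal data take a smooth probability density, rescaled to an interval of length $T^{2/5}$ in $[-10T,10T]$. Then $\|\partial_r^j\Psi\|_1\lesssim T^{-2j/5}$, and $\Psi$ has negligible mass outside $|r|\le19T$, which we discard. Put $I_j(t)=\int h\,\partial_r^j\Psi\,dr$. By Taylor's formula,
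\[
\int h(t-s,r-\rho)\Psi(t,r)\,dr=\Big[I_0+(\rho-ws)I_1+\tfrac12\big((\rho-ws)^2-\Delta s\big)I_2\Big](t-s)+O(\Lambda^CT^{-6/5}).
\]
Terms that do not involve $\rho$ integrate to zero against $\mu$. Hence
\[
I_0'(t)=\int\Big[\rho\big(I_1(t-s)-I_1(t)\big)+\tfrac12(\rho^2-2w\rho s)\big(I_2(t-s)-I_2(t)\big)\Big]d\mu+O(\Lambda^CT^{-6/5}).
\]
The differences telescope on integration in $t$, so $I_0(t_2)-I_0(t_1)=O(T^{-1/5})$. Up to $O(\e^K)$, the value $h(t,r)$ lies between the values of $q$ at the points corresponding to $r$ and $r+2L$. Since $q$ is monotone, we get the two inequalities by placing the support of $\Psi(t_2,\cdot)$ just to the right, or $2L$ to the left, of the given point.
\end{proof}

\section{Proof of Lemma \ref{p_closed}}\label{s_proof}

We prove everything here except \eqref{e_w}. Fix an integer $n$, large in terms of $K$. Formal series in $\e$ are truncated at order $n$ whenever they are used as numbers.

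\subsection*{Matched Solutions}

Given a function $\sigma(t)$, we seek a formal solution of \eqref{e_det} of the form
\[
\cU=U(\xi)+\sum_{k\ge1}\e^{2k}U_k,\qquad\xi=y-\sigma(t)/\gamma .
\]
Let $\alpha>0$ be the rate in $1-U\sim ce^{\alpha\xi}$ at $-\infty$. Let $\mathcal E$ be the class of smooth functions that, with all their derivatives, have two properties. They are $O(e^{\alpha'\xi})$ at $-\infty$ for each $\alpha'<\alpha$, and at $+\infty$ they equal $e^{-\xi}$ times a polynomial, plus $O(e^{-3\xi/2})$. For $G\in\mathcal E$, the equation $V''+2V'+f'(U)V=G$ has the solution
\[
V(\xi)=U'(\xi)\int_0^\xi\frac{e^{-2\xi_1}}{U'(\xi_1)^2}\int_{-\infty}^{\xi_1}e^{2\xi_2}U'(\xi_2)G(\xi_2)\,d\xi_2\,d\xi_1 .
\]
This lies in $\mathcal E$. At $+\infty$ one sees this from $(e^\xi V)''=e^\xi G+F'(U)e^\xi V$.

We can therefore solve for the $U_k$ in turn. Each is a polynomial in $\sigma',\sigma'',\dots$ with coefficients in $\mathcal E$, and each monomial carries at most $k$ derivatives in all. By induction, the polynomial in the tail of $U_k$ has degree at most $2k+1$ in $\xi$.

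From $(e^\xi U)''=e^\xi F(U)$ we get $\int e^\xi F(U)=A$ and $\int\xi e^\xi F(U)=0$. Since $\int e^\xi F'(U)U'=-A\ne0$, we may add a multiple of $U'$ to each $U_k$ so that $\int e^{\gamma\xi}F(\cU)d\xi=A$ to all orders. Then
\begin{equation}\label{e_moments}
A^{-1}\int y^je^{\gamma y}F(\cU)\,dy=e^\sigma M_j[\sigma],\qquad M_0=1,\quad M_1=\sigma+O(\e^2).
\end{equation}
Here $M_j$ is a series in $\e^2$. Its $k$th coefficient is a polynomial in $\sigma,\sigma',\dots$ with at most $k$ derivatives per monomial.

In $\e A^{-1}e^{\gamma y}\cU$, replace $U$ and each $U_k$ by its tail, and write $\e\xi=x-\e\sigma/\gamma$. By the bound on the degrees, the result is a formal power series in $(x,\e)$. It solves \eqref{e_heat} and equals $e^\sigma(x-\e\sigma)$ plus terms of degree at least $3$. Its value and $x$-derivative at $x=0$ are thus $e^\sigma P[\sigma]$ and $e^\sigma Q[\sigma]$, where
\[
P[\sigma]=-\e\sigma+O(\e^3),\qquad Q[\sigma]=1+O(\e^2).
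\]

We call a pair of series $z=\sum\e^kz_k(t,x)$ and $\sigma=\sum\e^k\sigma_k(t)$ \emph{matched} if $z$ solves \eqref{e_heat} and has these Cauchy data at $x=0$. Its \emph{composite} $\tilde u$ equals $\cU$ for $y\le\e^{-1/2}$ and $A\e^{-1}e^{-\gamma y}z(t,\e y)$ for $y\ge2\e^{-1/2}$, joined by a smooth cutoff. The equation $P[\sigma_*]=0$ has a constant solution $\sigma_*=O(\e^2)$. It gives a stationary matched pair with $z_*=(1+O(\e^2))\pi^{-1}\sin\pi x$.

\begin{lem}\label{p_matched}
Let $(d,\vartheta)$ be $(1,1)$ or $(1/40,0)$, and let $0\le\lambda(t)\le e^{R^2}$ vanish for $t<t_0$. There is a matched pair on $0\le x\le d$, equal to $(z_*,\sigma_*)$ for $t\le t_0$, with
\[
(z-z_*)(t,d)+\vartheta z(t,0)=\lambda(t).
\]
For $t\le t_0+R$, writing $b=e^{\sigma_0}\ge1$, we have
\[
z_0\gtrsim x(d-x)b,\qquad|\partial_t^j\sigma_k|\pl1,\qquad|\partial_t^j\partial_x^iz_k|\pl b,
\]
where the last bound is restricted to $x\le2\sqrt\e$ if $k=0$. The composite solves \eqref{e_det} for $y<d/\e$ with error at most $\e^{2K}|\tilde u|$.
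\end{lem}

\begin{proof}
Let $\cK(t,x)$ be the Poisson kernel of \eqref{e_heat} for the end $x=d$, and put $\eta=\pi^2/d^2-\pi^2$. Then $z_0=\pi^{-1}\sin\pi x+\cK*\lambda$ and $b=\partial_xz_0(t,0)$. The eigenfunction expansion and the method of images give $\partial_x\cK(t,0)=2\pi^2d^{-3}e^{-\eta t}\theta(t/d^2)$ and
\begin{equation}\label{e_kernel}
\cK\asymp(d-x)\min(1,x/t)\,t^{-3/2}e^{-(d-x)^2/4t}\quad(t\le1),\qquad\cK\asymp x(d-x)e^{-\eta t}\quad(t\ge1).
\end{equation}
In particular $\cK\gtrsim x(d-x)\partial_x\cK(t,0)$, and $e^{\eta t}b(t)$ is nondecreasing. For $x\le2\sqrt\e$, every derivative of $\cK$ is $\pl\partial_x\cK(t,0)+e^{-R^3}$, as one sees by treating $t\le R^{-4}$ and $t\ge R^{-4}$ separately. This proves the bounds for $k=0$.

For $k\ge1$, the boundary value $\varpi_k=z_k(t,0)$ is $b$ times a polynomial in $\sigma_0,\dots,\sigma_{k-1}$ and their derivatives. So $|\partial_t^j\varpi_k|\pl b$ by induction. We solve \eqref{e_heat} for $z_k-z_{*k}$ with boundary values $\varpi_k$ and $-\vartheta\varpi_k$. Then
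\begin{equation}\label{e_zk}
|\partial_t^j(z_k-z_{*k})|\lesssim(1+t-t_0)\sup_{s\le t}e^{-\eta(t-s)}|\partial_t^j\varpi_k(s)|\pl b(t).
\end{equation}
Spatial derivatives follow from the equation and interpolation. The condition on $\partial_xz_k(t,0)$ then determines $\sigma_k$ and gives its bounds.

For $y\le2\e^{-1/2}$ we have $\e^{2k}|U_k|\pl\e^kU$. So the residual of the truncated $\cU$ is $\pl\e^{n/2-C}U$. In the overlap, the two pieces have the same Taylor series in $(x,\e)$. They therefore agree, with the derivatives that we need, to relative order $\e^{n/2-C}$. Beyond the overlap the residual is $F(\tilde u)$, and $\tilde u$ is negligible there.
\end{proof}

\subsection*{A Family of Laplace Functionals}

Fix a smooth probability density $\chi$ supported in $(-1,0)$. For $1\le i\le n$, let $\chi_i$ be its rescaling to $(-i\ell/n,0)$. A \emph{source} is a finite nonnegative combination $\lambda$ of translates of the $\chi_i$, supported in $[-\ell,\Lambda^3]$, such that
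\[
B=B(\lambda):=1+2\pi^2\int\lambda\le e^{\Lambda^3}.
\]
We write $\lambda_s=\lambda(\cdot-s)$.

Apply Lemma \ref{p_matched} to the nonlinearity $u(1-u)$, with $(d,\vartheta)=(1,1)$ and data $\lambda(-t)$. Reflect the result in space and time:
\[
\phi(t,x)=z(-t,1-x),\qquad\psi_\lambda(t,y)=\tilde u(-t,\e^{-1}-y).
\]
We multiply $\psi_\lambda$ by a cutoff that vanishes for $y\le R/2$ and equals one for $y\ge R/2+1$. By \eqref{e_zk}, $|z_1|\lesssim\Lambda^6b$. Since $R=\Lambda^7$,
\begin{equation}\label{e_positive}
\phi\ge\phi_0/2\ge(2\pi)^{-1}\sin\pi x\quad\text{for }\e R/2\le x\le1-\sqrt\e .
\end{equation}
In particular $\psi_\lambda\ge0$. The maximum principle for $\phi_0$, and Lemma \ref{p_matched} for $k\ge1$, give
\begin{equation}\label{e_phi}
|\partial_x^j\phi_k|\pl B\ell^{-j-1}.
\end{equation}
By \eqref{e_eps}, for $R/2+1\le y\le1/(2\e)$,
\begin{equation}\label{e_pairing}
2N\e^{-2}\psi_\lambda(t,y)=e^{-R}A^{-1}e^{\gamma y}\phi(t,\e y).
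\end{equation}
The factor $e^{-R}$ makes the region $y\le2R/3$ negligible in all the integrals below.

The function $\psi_0$ in Lemma \ref{p_closed} is the one for $\lambda=0$. It has the stated bounds because, for $\xi\le0$, we have $1-U\gtrsim e^{\alpha\xi}$ and $|U_k|\lesssim e^{\alpha'\xi}$ for all $\alpha'<\alpha$.

For a given shift $r$, define the rate of saturation in the bulk by
\[
a(t)=e^{-R}A^{-1}\int_0^{\e^{-1/2}}e^{\gamma y}F(u(t,y+r))\,dy .
\]
Then put
\[
Y=2N\int u(t,y+r)\psi_\lambda(0,y)\,dy+\int_{-\ell}^0\lambda(s)a(t+s)\,ds,\qquad H_\lambda=e^{-Y},\qquad h_\lambda(t,r)=\E H_\lambda .
\]
Thus $h_0=h$. Since $\psi_{\lambda_s}(0,\cdot)=\psi_\lambda(-s,\cdot)$, formula \eqref{e_ito} gives
\begin{equation}\label{e_dynkin}
\partial_th_0=\E\cV_0,\qquad h_\lambda(t,r)=h_{\lambda_{\Lambda^2}}(t-\Lambda^2,r)+\int_0^{\Lambda^2}\E\cV_{\lambda_s}(t-s,r)\,ds .
\end{equation}
Here, with $\psi=\psi_\lambda$ and $\mathcal D\psi=\e^2\psi_t+\psi_{yy}-2\gamma\psi_y+\psi-\psi^2$ evaluated at time $0$,
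\begin{equation}\label{e_V}
\cV_\lambda(t,r)=H_\lambda\Big\{2N\e^{-2}\int\big[-u\,\mathcal D\psi+F(u)\psi+(g(u)-u)\psi^2\big]dy-\lambda(0)a(t)\Big\}.
\end{equation}
Away from the cutoff, $|\mathcal D\psi|\le\e^{2K}\psi$. It follows that, in all cases,
\begin{equation}\label{e_crude}
|\cV_\lambda|\le e^{3\Lambda^3}(1+Y)e^{-Y}.
\end{equation}

We treat the two terms in \eqref{e_dynkin} in turn. First, a source far in the future only translates the test function.

\begin{lem}\label{p_relax}
There is a polynomial $\rho_\lambda$ in $\e$, with $|\rho_\lambda-\log B|\pl\e^2$, such that
\[
h_{\lambda_{\Lambda^2}}(t,r)=h_0(t,r-\rho_\lambda)+O(\e^K).
\]
\end{lem}

\begin{proof}
We work with the pair $(z,\sigma)$ before reflection, and count time from the end of the support of the data. Then $z_0$ tends to $B\pi^{-1}\sin\pi x$, with errors $\pl Be^{-t}$ in all derivatives for $t\ge1$.

For $k\ge1$, the function $z_k-\varpi_k(t)\cos\pi x$ vanishes at both ends. It solves \eqref{e_heat} with forcing $-\varpi_k'\cos\pi x$, which is orthogonal to $\sin\pi x$. So its first sine mode is constant, and the other modes decay at rate at least $3\pi^2$. By induction, $z_k$ and $\sigma_k$ converge, with errors $\pl Be^{-t}$ and $\pl e^{-t}$.

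The limit is a stationary matched pair. Such a pair is determined by the constant $\sigma$, so it is a translate,
\[
\sigma=\sigma_*+\gamma\rho,\qquad z=e^{\gamma\rho}z_*(x-\e\rho),
\]
for some series $\rho$. Comparing first sine modes gives $\rho=\log B+O(\e^2)$, with coefficients $\pl1$. Let $\rho_\lambda$ be the truncation of $\rho$. Then $\psi_{\lambda_{\Lambda^2}}(0,y)=(1+O(\e^K))\psi_0(y+\rho_\lambda)$ for $y\ge2R/3$. The claim follows since $Ye^{-Y}$ is bounded.
\end{proof}

\subsection*{The Saturation Term}

Define, as a series in $\e$,
\[
V_\lambda[\sigma]=e^{\sigma-R}\Big\{\sum_{j\ge0}\frac{\e^j}{j!}\,\partial_x^j\phi(0,0)\,M_j[\sigma]-\lambda(0)\Big\}.
\]
The term of order zero vanishes, because $\phi_0(t,0)=\lambda(t)$. With $b=-\partial_x\phi_0(0,1)$ and $p=\partial_x\phi_0(0,0)$, the boundary condition gives $\phi_1(0,0)=b\log b$. Hence
\begin{equation}\label{e_V1}
V_\lambda[\sigma]=\e\,e^{\sigma-R}(b\log b+p\sigma)+\cdots .
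\end{equation}
If $\lambda=0$, then $b=p=1$ and there is no term of order $\e^2$.

The next lemma shows that the random front is a matched solution whenever it matters. It requires no information on the state of the tip.

\begin{lem}\label{p_front}
Let $L/4\le t\le\e^2T$ and $|r|\le21T$. On $\Omega\cap\{Y\le\Lambda^4\}$ there is a smooth function $\sigma$ on $[t-1,t]$ such that
\begin{equation}\label{e_good}
|\sigma^{(j)}|\pl1,\qquad a(s)=e^{\sigma(s)-R}\big(1+O(\e^{K+1})\big)+O(e^{-R/2}),\qquad Be^{\sigma(t)-R}\lesssim\Lambda^4,
\end{equation}
and $\cV_\lambda=H_\lambda V_\lambda[\sigma](t)+O(\e^K)$.
\end{lem}

\begin{proof}
Shift $u$ so that $r=0$. Since $f'\le1$, the weighted positive part $e^{\gamma y}(u_1-u_2)_+$ of a subsolution minus a supersolution of \eqref{e_det} is a subsolution of \eqref{e_heat}. We apply this to $\bar u$ from Lemma \ref{p_noise}. For $y\le1/(10\e)$ the weighted errors $e^{\gamma y}N^{-1/4}$ are negligible.

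\emph{Step 1: an upper bound in the past.} We claim that
\begin{equation}\label{e_past}
\int_{y_1}^{y_1+1}e^{\gamma y}u(s,y)\,dy\le e^{4001R}\quad\text{for }y_1\le\frac1{30\e},\quad t-R-1\le s\le t-\e^2 .
\end{equation}
Let $y_0=4000R$. The claim is trivial for $y_1\le y_0+1$. Suppose it fails for a larger $y_1$. As $f\ge0$, at time $s+\e^2$ we have $e^{\gamma y}\bar u\ge\e^3e^{\gamma y_0}$ on $[y_1,y_1+1]$.

Let $\underline z$ solve $\underline z_t=\underline z_{xx}$ on $y_0\le y\le y_0+1/(20\e)$, with zero boundary values and with initial data $\e^3e^{\gamma y_0}1_{[y_1,y_1+1]}$. Then $e^{-\gamma y}\underline z\le\e^3$. It is a subsolution of \eqref{e_det}, because $\e^{-2}F(u)\le\pi^2u$ at such heights. Its first mode decays at rate $400\pi^2<3950$. So at time $t$ the integral of $e^{\gamma y}u$ over the interval exceeds $e^{2R}$. But \eqref{e_positive} and \eqref{e_pairing} bound that integral by $C\e^{-3}e^RY$. This contradiction proves \eqref{e_past}.

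Using $f(u)\le u$ over a time $\e^2$, we deduce that $e^{\gamma y}u(s,y)\le e^{4002R}$ for $y\le1/(40\e)$ and $t-R\le s\le t$.

\emph{Step 2: comparison with a matched solution.} Put $Z=\e A^{-1}e^{\gamma y}u$. Apply Lemma \ref{p_matched} to $f$, with $(d,\vartheta)=(1/40,0)$, $t_0=t-R$, and data $Z(s,d)$ for $t_0\le s\le t$. Let $\sigma$ and $\tilde u$ be the result, and put $\tilde Z=\e A^{-1}e^{\gamma y}\tilde u$.

On $0\le x\le d$, the function $\e A^{-1}e^{\gamma y}|\bar u-\tilde u|$ is a subsolution of \eqref{e_heat} up to a forcing $\pl\e^{2K-2}e^\sigma$. Its boundary values are $O(1)$, and initially it is at most $e^{4002R}$. The Dirichlet decay rate is $\eta>15000$, and $e^{\eta s+\sigma_0(s)}$ is nondecreasing. Therefore
\begin{equation}\label{e_close}
|Z-\tilde Z|\pl\e^{2K-2}e^{\sigma(s)}+1\quad\text{for }t-1\le s\le t,\quad0\le x\le d .
\end{equation}
As $F$ is Lipschitz, \eqref{e_moments} now gives the formula for $a(s)$.

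\emph{Step 3: the bound on $Be^{\sigma-R}$.} By \eqref{e_close}, $Z(t,x)\ge cxe^{\sigma(t)}-C\Lambda^C$ on $[\sqrt\e,d/2]$. The kernel estimate \eqref{e_kernel} for the unit interval gives
\[
\int_{\sqrt\e}^{d/2}x\,\phi_0(0,x)\,dx\gtrsim1+\int_\e^\infty\lambda .
\]
So the first term of $Y$ is at least $ce^{\sigma(t)-R}(1+\int_\e^\infty\lambda)$, up to a negligible error. In the same sense the second term is at least $ce^{\sigma(t)-R}\int_{-\ell}^0\lambda$. Since $\int_0^\e\lambda\lesssim\e\ell^{-1}B$, we obtain $Be^{\sigma(t)-R}\lesssim1+Y$.

\emph{Step 4: the drift.} The term with $\mathcal D\psi$ contributes $O(\e^{2K-2})$ to \eqref{e_V}. For $y\ge\e^{-1/2}$ we have $\log(N\psi)\ge\e^{-1/2}/2$. So $Y\le\Lambda^4$ and Lemma \ref{p_noise}(c) make $u$ uniformly negligible there. Both remaining integrands are $O(u^2\psi)$, so this region contributes a negligible amount.

For $y\le\e^{-1/2}$ we have $\psi\le N^{-1/2}$, and only $F(u)\psi$ matters. Insert \eqref{e_pairing}, replace $u$ by $\tilde u$ using \eqref{e_close}, and expand $\phi(0,\e y)$ at $0$. By \eqref{e_moments}, the braces in \eqref{e_V} become $V_\lambda[\sigma]$. By \eqref{e_phi} and Step 3, the errors are $O(\e^K)$.
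\end{proof}

We now write $V_\lambda$ as a combination of exponentials. This is what closes the system.

\begin{lem}\label{p_mixture}
Let $B(\lambda)\le e^{\Lambda^3/2}$. There is a signed measure $\nu_\lambda=\sum_{k=1}^n\e^k\nu_{\lambda,k}$ on sources $\lambda'=\lambda+\sum s_i\chi_i$, with $s_i\ge0$ and $B(\lambda')\le e^{3\Lambda^2}B(\lambda)$, such that
\[
V_\lambda[\sigma](t)=\int\exp\Big(-\int(\lambda'-\lambda)(s)\,a(t+s)\,ds\Big)\nu_\lambda(d\lambda')+O(\e^K)
\]
for all functions $\sigma$ and $a\ge0$ satisfying \eqref{e_good}. Each $\nu_{\lambda,k}$ is independent of $\e$, has total mass zero, and has total variation $\pl\ell^{-k-3/2}$. In particular, $\|\nu_\lambda\|\le\e^{4/5}$.
\end{lem}

\begin{proof}
By \eqref{e_moments} and \eqref{e_phi}, the coefficient of $\e^k$ in $V_\lambda$ is $Be^{\sigma-R}$ times a polynomial in $\sigma,\sigma',\dots$ of bounded degree. A monomial with $l$ derivatives has coefficient $\pl\ell^{l-k-1}$. Put $A_i=B\int\chi_i(s)a(t+s)\,ds$. We first suppose that $Be^{\sigma(t)-R}\ge e^{-\Lambda^2}$, so that the error $O(e^{-R/2})$ in \eqref{e_good} is negligible relative to $a$.

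Consider $\varphi(\tau)=\log\int\chi(s)e^{\sigma(t+\tau s)}ds$. Its derivatives are $\pl1$, and $\varphi(0)=\sigma(t)$. For $j\ge1$, $\varphi^{(j)}(0)$ is a nonzero multiple of $\sigma^{(j)}(t)$ plus monomials in lower derivatives, each with $j$ derivatives in all. We may therefore express the derivatives of $\sigma$ through those of $\varphi$ at $0$, keeping the number of derivatives in each monomial. Now
\[
\varphi(i\ell/n)=\log A_i+R-\log B+O(\e^{K+1}).
\]
By Lagrange interpolation, $\ell^j\varphi^{(j)}(0)$ is a fixed linear combination of these values, with error $\pl\ell^n$. In the same way, $Be^{\sigma(t)-R}$ is a fixed combination of the $A_i$, with weights summing to one.

The coefficient of $\e^k$ has thus become a linear form in the $A_i$ times a polynomial in the $\log A_i$, with coefficients $\pl\ell^{-k-1}$. Substitute
\begin{equation}\label{e_subst}
A_i\approx\ell^{-1/2}\sum_{j=1}^n\frac{(1-e^{-\ell^{1/2}A_i})^j}j,\qquad
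\log A_i\approx\int_{e^{-2\Lambda^2}}^{e^{2\Lambda^2}}\big(e^{-s}-e^{-sA_i}\big)\frac{ds}s .
\end{equation}
The first error is $\pl\ell^{n/2}$, since $A_i\lesssim\Lambda^4$. The second is negligible. Multiplying out defines $\nu_{\lambda,k}$ and gives the bound on its variation. The total mass is zero because the first expression vanishes at $A_i=0$.

If instead $Be^{\sigma(t)-R}\le e^{-\Lambda^2}$, both sides of the claimed identity are negligible. Indeed, the first expression in \eqref{e_subst} is $O(A_i)$ and the second is $O(\Lambda^2)$.
\end{proof}

\subsection*{Iteration}

The sources $\lambda$ and $\lambda'$ agree at positive times, so $\psi_{\lambda'}(0,\cdot)=\psi_\lambda(0,\cdot)$. The exponential in Lemma \ref{p_mixture} is therefore $H_{\lambda'}/H_\lambda$. On $\{Y>\Lambda^4\}$, both $\cV_\lambda$ and $H_{\lambda'}\le H_\lambda$ are negligible, by \eqref{e_crude}. The contribution of $\Omega^c$ is negligible as well. Hence
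\[
\E\cV_\lambda(t,r)=\int h_{\lambda'}(t,r)\,\nu_\lambda(d\lambda')+O(\e^K).
\]
With \eqref{e_dynkin} and Lemma \ref{p_relax}, this gives
\begin{equation}\label{e_iterate}
h_\lambda(t,r)=h(t-\Lambda^2,r-\rho_\lambda)+\int_0^{\Lambda^2}\!\!\int h_{\lambda'}(t-s,r)\,\nu_{\lambda_s}(d\lambda')\,ds+O(\e^K).
\end{equation}

Start from $\partial_th=\int h_{\lambda'}\,d\nu_0+O(\e^K)$ and substitute \eqref{e_iterate} a total of $2K$ times. Each step moves the support of the source by at most $\Lambda^2$ and multiplies $B$ by at most $e^{3\Lambda^2}$. So all sources remain admissible. Each step gains a factor $\Lambda^2\e^{4/5}$, so the remainder is $O(\e^K)$. The other terms form the right side of \eqref{e_closed}, and this defines $\mu$.

Every term ends with an integration against a measure of mass zero, followed by the fixed delay $\Lambda^2$. Thus the $s$-marginal of $\mu$ vanishes. The moments of $\mu$ are polynomials in $\e$ of bounded degree, because the $\nu_\lambda$ and the $\rho_\lambda$ are. This proves Lemma \ref{p_closed}, apart from \eqref{e_w}.

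\section{The Universal Coefficients}\label{s_coeff}

It remains to prove \eqref{e_w}. For a function $M$ on sources, put
\[
\cN M(\lambda)=\int M\,d\nu_\lambda,\qquad\cR M(\lambda)=\int_0^{\Lambda^2}\cN M(\lambda_s)\,ds .
\]
Let $\beta$ be complex with $|\beta|\le R^{-2}$, and set $\kappa_\beta=R+\log(2\pi^2)+(\Gamma'/\Gamma)(1+\beta)$. Thus $\kappa_0=\kappa$. By the construction of $\mu$ and Lemma \ref{p_relax},
\begin{equation}\label{e_two_terms}
\hat\mu(\beta):=\int e^{-\beta\rho}d\mu=\cN B^{-\beta}(0)+\cN\cR B^{-\beta}(0)+O(\e^{9/4}).
\end{equation}

\emph{The first term.} We use the identity
\[
B^{-\beta}-1=\frac1{\Gamma(\beta)}\int_0^\infty s^{\beta-1}(e^{-sB}-e^{-s})\,ds .
\]
Apply Lemma \ref{p_mixture} to the constant functions $a=2\pi^2s$ and $\sigma=R+\log a$. Values of $a$ below $e^{-R}$ or above $\Lambda^4/B$ contribute negligibly. Up to $O(\e^{K-1})$, we obtain
\[
\cN B^{-\beta}(\lambda)=\frac1{\Gamma(\beta)}\int_0^\infty s^{\beta-1}e^{-sB}\,V_\lambda\big[R+\log(2\pi^2s)\big]ds .
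\]
With $\hat b=b/B$ and $\hat p=p/B$, \eqref{e_V1} gives
\begin{equation}\label{e_N}
\cN B^{-\beta}(\lambda)=2\pi^2\e\beta B^{-\beta}\big[\hat b\log\hat b+(\hat b-\hat p)\log B+\kappa_\beta\hat p\big]+O(\e^{9/5}).
\end{equation}
For $\lambda=0$ the error is $\pl\e^3$. So the first term of \eqref{e_two_terms} is $G_1:=2\pi^2\e\beta\kappa_\beta$, up to that error.

\emph{Integration in time.} Let $\lambda$ be supported in $[-\ell,0]$, and put $\zeta=1-1/B$. Write $b(s)$ and $p(s)$ for the values attached to $\lambda_s$. The Laplace transforms of $b-1$ and $p-1$ at $\omega$ are that of $\lambda(-\,\cdot)$ multiplied by $k/\sin k$ and by $-k\cot k$, where $k=\sqrt{\pi^2-\omega}$. Both factors equal $2\pi^2/\omega-3/2+O(\omega)$. Hence
\[
\int_0^\infty(\hat b-1)\,ds=\int_0^\infty(\hat p-1)\,ds=-\frac{3\zeta}{4\pi^2}+O(\ell),
\]
and the tails beyond $\Lambda^2$ are negligible.

Next, $1-\hat b(s)$ lies between $\zeta(1-\theta(s))$ and $\zeta(1-\theta(s-\ell))$, where $\theta=0$ at negative times. Also
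\[
\hat b\log\hat b=(\hat b-1)+\sum_{j\ge2}\frac{(1-\hat b)^j}{j(j-1)} .
\]
Integrating \eqref{e_N} in $s$ therefore gives
\begin{equation}\label{e_R}
\cR B^{-\beta}(\lambda)=B^{-\beta}\Big[\Lambda^2G_1-\frac32\e\beta(1+\kappa_\beta)\zeta+2\pi^2\e\beta\sum_{j\ge2}\frac{\theta_j\zeta^j}{j(j-1)}\Big]+O(\e\ell R).
\end{equation}

\emph{The second term.} The measure $\nu_{0,1}$ represents $a(R+\log a)$, which contains no derivatives. So $\|\nu_0\|\pl\e\ell^{-1/2}$, and the error in \eqref{e_R} contributes $\pl\e^2\ell^{1/2}$ to \eqref{e_two_terms}.

The main part of \eqref{e_R} is $\e$ times a function $M(B)$ with $M''\pl1$ and $M'\pl B^{-1/2}$. On such a function, the first expression in \eqref{e_subst} acts as $-2\pi^2\partial_B$, with error $\pl\ell^{1/2}$. The factor $e^{-sA_i}$ acts as the shift $B\mapsto B+2\pi^2s$. Since the interpolation weights sum to one,
\[
\cN M(0)=2\pi^2\e\Big\{\int_0^\infty\big[M'(1+2\pi^2s)-e^{-s}M'(1)\big]\frac{ds}s-RM'(1)\Big\}+O(\e\ell^{2/5}).
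\]
We evaluate the braces for the three parts of \eqref{e_R}. For $M=B^{-\beta}$ they equal $\beta\kappa_\beta$. For $M=\zeta B^{-\beta}=B^{-\beta}-B^{-\beta-1}$ they equal
\[
\beta\kappa_\beta-(\beta+1)\kappa_{\beta+1}=-(1+\kappa_\beta).
\]
For the series, $M(1)=M'(1)=0$, so they equal $\int_1^\infty M(B)(B-1)^{-2}dB=\int_0^1M\zeta^{-2}d\zeta$. Altogether,
\[
\hat\mu(\beta)=G_1+\Lambda^2G_1^2+\e^2\beta\big[3\pi^2(1+\kappa_\beta)^2+4\pi^4\Theta(\beta)\big]+O(\e^2\ell^{1/3}).
\]

By Cauchy's formula we may differentiate at $\beta=0$, at the cost of powers of $R$ in the error. Then $w=-\hat\mu'(0)$ is the first line of \eqref{e_w}. The first term of $\mu$ has delay exactly $\Lambda^2$, so $\int\rho s\,d\mu=\Lambda^2w+O(\e^{3/2})$. Hence
\[
\Delta=\hat\mu''(0)-2\Lambda^2w^2+o(\e^2).
\]
The term $\Lambda^2G_1^2$ cancels against $2\Lambda^2w^2$, and $\partial_\beta\kappa_\beta=\pi^2/6$ at $\beta=0$. This gives the second line of \eqref{e_w}, and completes the proofs of Lemma \ref{p_closed} and Theorem \ref{p_theorem}. \qed

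\end{document}
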